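\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Affine spaces with uncountably many real forms]{Twisted families of spheres and affine spaces with uncountably many real forms}
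\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the affine space of any dimension $\geq3$, and the product of the $2$-sphere with an affine space of any dimension $\geq1$, have a continuum of pairwise non-isomorphic real forms. These occur in algebraic families of arbitrarily large dimension. Both ranges are optimal. More generally, we determine which smooth affine quadrics have infinitely many real forms.
\end{abstract}

\maketitle

\section*{Introduction}

A real form of a real algebraic variety $X$ is a real variety which becomes isomorphic to $X$ over $\C$. How many there are, up to isomorphism, is already a delicate question for the simplest affine varieties: the affine spaces $\A_\R^n$, the spheres $\Sph^d=\{x_0^2+\cdots+x_d^2=1\}$ and their products. In dimension two it can be settled by means of the amalgamated product structure of the automorphism groups. Thus $\A_\R^2$ is its own only real form, by Kambayashi \cite{Kam}, and $\Sph^2$ has exactly four, the quadrics $x^2\pm y^2+z^2=\pm1$, by Blanc, Bot and Poloni \cite{BBP}.

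Projective varieties with infinitely many real forms were constructed by Lesieutre \cite{Le} and Dinh--Oguiso \cite{DO}, and rational projective surfaces with this property by Dinh--Oguiso--Yu \cite{DOY}. In the affine case, Dubouloz, Freudenburg and Moser-Jauslin \cite{DFM} proved that $\Sph^2\times\A_\R^2$ has at least countably infinitely many real forms. These are total spaces of vector bundles on $\Sph^2$, and their real loci are pairwise non-homeomorphic. For $r\neq2$, vector bundles give only finitely many forms of $\Sph^2\times\A_\R^r$. Bot \cite{Bot} then found a smooth rational affine surface with a one-parameter family of real forms. For each $M$, Bot and Dubouloz \cite{BD} constructed a smooth quasi-projective surface, depending on $M$, with an $M$-parameter family of real forms, and they asked whether the number of parameters can be unbounded for a single variety. As for $\A_\R^n$ with $n\geq3$, even the existence of one nontrivial form is recorded as an open problem in \cite{BBP} and \cite[\S6]{Gu}.

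Let us say that a real affine variety $X$ has \emph{unbounded moduli of real forms} if for every $M\geq1$ there exist a Zariski open subset $\Delta\subset\A_\R^M$ with $\Delta(\R)=\R^M$ and a morphism $\mathcal X\to\Delta$ with two properties: $\mathcal X_\C$ is isomorphic to $\Delta_\C\times X_\C$ over $\Delta_\C$, and the fibers over distinct real points of $\Delta$ are non-isomorphic real varieties. Such an $X$ has exactly $2^{\aleph_0}$ real forms, since there are only that many finitely generated $\R$-algebras up to isomorphism. Our main result is the following:

\begin{thm}\label{thm:main}
The varieties $\A_\R^n$, $n\geq3$, and $\Sph^2\times\A_\R^r$, $r\geq1$, have unbounded moduli of real forms. In particular, each of them has a continuum of pairwise non-isomorphic real forms.
\end{thm}

By the results on surfaces quoted above, neither range can be enlarged. Each of the forms we construct shares with the given variety a Zariski open subset containing all the real points of both. So these forms are rational and, unlike those of \cite{DFM}, they all have the same real locus.

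We view $\A_\R^3$ and $\Sph^2\times\A_\R^1$ as families of spheres over a line, and we reglue finitely many pairs of conjugate non-real fibers by nonlinear automorphisms of the complex quadric. Over $\C$, these automorphisms belong to additive group actions, and the regluing can be undone by interpolation. Over $\R$, the regluing forces every regular function which is not constant on the spheres to grow fast on the real locus. The sublevel sets of such a function then have small volume for the canonical volume form. This makes the family of spheres intrinsic, and the positions of the reglued fibers become moduli.

The contrast between a compact real form and its split complexification is also the source of Parimala's non-extended quadratic spaces over $\R[x,y]$ \cite{Pa}, which suggested our construction. Automorphisms of a conic bundle over the punctured line are used to produce real forms in \cite{BD}. The automorphisms of quadrics that we use are the familiar triangular ones \cite{ML}, and interpolation by multiples of locally nilpotent derivations is a standard tool for flexible varieties \cite{AFKKZ}.

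The same method settles the question for all smooth affine quadrics:

\begin{thm}\label{thm:quadrics}
Let $Q\subset\A_\R^{n+1}$ be a smooth geometrically integral quadric hypersurface. If $n\leq2$, or if $Q_\C\simeq(\A_\C^1\setminus\{0\})\times\A_\C^2$, then $Q$ has finitely many real forms. In every other case, $Q$ has unbounded moduli of real forms.
\end{thm}

For instance, the spheres $\Sph^n$, $n\geq3$, and the variety underlying $\mathrm{SL}_2$ have a continuum of real forms.

Section 1 collects two cancellation statements and an inequality for polynomials on spheres. In Section 2 we construct the twisted families and describe their regular functions. Theorem \ref{thm:main} is proved in Section 3. In Section 4 we write down explicit real structures on $\A_\C^3$, exhibit real forms of $\A_\R^3$ with exactly four automorphisms, and prove Theorem \ref{thm:quadrics}.

\section{Preliminaries}

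All varieties are geometrically integral, and $\R[X]$ denotes the coordinate ring of a real affine variety $X$. If $X$ is smooth and $X(\R)\neq\emptyset$, then $X(\R)$ is Zariski dense in $X$.

\subsection{Real structures and locally nilpotent derivations}

A real structure on a finitely generated $\C$-algebra $A$ is an antilinear ring involution $\sigma$ of $A$. The ring of invariants satisfies $A^\sigma\otimes_\R\C=A$, and two real structures have isomorphic $\R$-algebras of invariants if and only if they are conjugate under a $\C$-automorphism of $A$.

A locally nilpotent derivation $D$ of a domain containing $\Q$ defines an automorphism $\exp(D)$. We use the following standard facts, see \cite{Fr}. If $Dh=0$, then $hD$ is locally nilpotent. If $Dh\in(h)$, then $Dh=0$. If the domain is finitely generated and graded, then the homogeneous component of $D$ of highest degree is locally nilpotent. A real affine variety $X$ is called \emph{rigid} if $\R[X]$ has no nonzero locally nilpotent derivation.

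\subsection{Cancellation}

The first assertion below follows from a theorem of Makar-Limanov, see \cite{CML}. We include the short argument.

\begin{lem}\label{lem:cancel}
Let $X$ and $X'$ be smooth real affine varieties with real points. Then $X\simeq X'$ in each of the following situations:

a) $X$ and $X'$ are rigid, and $X\times\A_\R^1\simeq X'\times\A_\R^1$.

b) Every regular function on $X$ or $X'$ which is bounded on the real locus is constant, and $X\times\Sph^d\simeq X'\times\Sph^d$ for some $d\geq1$.
\end{lem}

\begin{proof}
a) Grade $\R[X][w]$ by the degree in $w$. Let $D$ be a nonzero locally nilpotent derivation of this ring, and let $D_n$, $n\geq-1$, be its component of highest degree. If $n\geq0$, then $D_nw\in(w)$, so $D_nw=0$ and $D_n=w^nD'$ for a nonzero locally nilpotent derivation $D'$ of $\R[X]$. This is excluded, so $n=-1$ and $D$ vanishes on $\R[X]$. Since $\R[X]$ is the kernel of $\partial/\partial w$, it is therefore the intersection of the kernels of all locally nilpotent derivations of $\R[X][w]$. The same holds for $X'$.

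b) A regular function on $X\times\Sph^d$ which is bounded on the real locus is constant on $X\times\{s\}$ for every real point $s$, so it belongs to $\R[\Sph^d]$ by density. Conversely, the elements of $\R[\Sph^d]$ are bounded. An isomorphism $X\times\Sph^d\simeq X'\times\Sph^d$ thus lies over an automorphism of $\Sph^d$, and we restrict it to the fiber over a real point.
\end{proof}

\subsection{Sublevel sets of polynomials on spheres}

Let $S^{k+1}\subset\R^{k+2}$ be the unit sphere, with its usual measure $d\xi$, and let $\|F\|$ be the supremum norm of a function $F$ on it. We need a crude inequality of Remez type, cf.\ \cite{BG}.

\begin{lem}\label{lem:remez}
For $k,m\geq1$ there is a constant $C$ with the following property. For every polynomial $F$ of degree at most $m$ with $\|F\|\neq0$ and every $T>0$, the set $\{\xi\in S^{k+1},\ |F(\xi)|\leq T\}$ has measure at most $C(T/\|F\|)^{1/(2m)}$.
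\end{lem}

\begin{proof}
Put $\rho=(T/\|F\|)^{1/(2m)}$. Since the sphere has finite measure, we may assume that $\rho\leq1/2$. Choose $\xi_0$ with $|F(\xi_0)|=\|F\|$ and write $\xi=\xi_0\cos\theta+\zeta\sin\theta$, where $\theta\in[0,\pi]$ and $\zeta$ is a unit vector orthogonal to $\xi_0$. Then $d\xi=\sin^k\theta\,d\theta\,d\zeta\leq d\theta\,d\zeta$.

For fixed $\zeta$ we have $|F(\xi)|=|P(z)|$, where $z=\exp(i\theta)$ and $P$ is a complex polynomial of degree at most $2m$ with $|P(1)|=\|F\|$. If $|P(z)|\leq T$, then the product of the ratios $|z-z_j|/|1-z_j|$ over the roots $z_j$ of $P$ is at most $\rho^{2m}$. One of these ratios is then at most $\rho$. This gives $|z-z_j|\leq\rho(2+|z-z_j|)$, hence $|z-z_j|\leq4\rho$. So $z$ lies in one of at most $2m$ discs of radius $4\rho$, and each of these meets the unit circle in an arc of length at most $8\pi\rho$. It remains to integrate over $\zeta$.
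\end{proof}

\section{Twisted families of spheres over the affine line}

\subsection{The untwisted family}

Fix an integer $k\geq1$ and a monic polynomial $q\in\R[t]$ without multiple complex roots, possibly $q=1$. Let $W\subset\A_\R^{k+3}$ be the smooth variety of dimension $k+2$ defined by
\[
x_1^2+x_2^2+y_1^2+\cdots+y_k^2=q(t).
\]
For $q=t$ it is $\A_\R^{k+2}$, for $q=1$ it is $\Sph^{k+1}\times\A_\R^1$, and for $q=t^2+1$ it is a real form of $\Sph^{k+2}$. With $u=x_1+ix_2$ and $v=x_1-ix_2$, the coordinate ring of $W_\C$ is
\[
A=\C[t,u,v,y_1,\dots,y_k]/(uv+y_1^2+\cdots+y_k^2-q(t)).
\]
Its real structure $\sigma$ exchanges $u$ and $v$ and fixes the other variables. The ring $A$ is a free $\C[t]$-module, with basis the \emph{reduced monomials}
\[
u^\alpha v^\beta y^\kappa=u^\alpha v^\beta y_1^{\kappa_1}\cdots y_k^{\kappa_k},\qquad\alpha\beta=0.
\]
Since $A[u^{-1}]=\C[t,u^{\pm1},y_1,\dots,y_k]$ and $u$ is not invertible in $A$, the units of $A$ are constant.

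By adjunction, $\omega=x_1^{-1}dt\wedge dx_2\wedge dy_1\wedge\cdots\wedge dy_k$ is a regular nowhere vanishing form of top degree on $W$. Apart from finitely many, the real points of $W$ are the points $(t,x,y)=(\tau,\sqrt{q(\tau)}\,\xi)$ with $q(\tau)>0$ and $\xi\in S^{k+1}$. In these coordinates, the measure defined by $\omega$ is
\begin{equation}\label{eq:measure}
|\omega|=q(\tau)^{k/2}\,d\tau\,d\xi.
\end{equation}

For $l=1,\dots,k$, the $\C[t]$-derivation
\[
\delta_l=u^2\frac{\partial}{\partial y_l}-2uy_l\frac{\partial}{\partial v}
\]
of $A$ is locally nilpotent. Put $K=\C(t)$ and $A_K=A\otimes_{\C[t]}K$. For $\lambda\in K$, the automorphism $\exp(\lambda\delta_l)$ of $A_K$ is given by
\begin{equation}\label{eq:exp}
y_l\mapsto y_l+\lambda u^2,\qquad v\mapsto v-2\lambda uy_l-\lambda^2u^3,
\end{equation}
the other variables being fixed. It preserves $\omega$, which is a constant multiple of $u^{-1}dt\wedge du\wedge dy_1\wedge\cdots\wedge dy_k$. By symmetry, so does $\exp(\lambda\,\sigma\delta_l\sigma)$.

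\subsection{Regluing along non-real fibers}\label{subsec:reglue}

A \emph{configuration} is a tuple $Z=(Z_1,\dots,Z_k)$ of pairwise disjoint nonempty finite subsets of the open upper half-plane. We put
\[
\Omega=\bigcup_{l=1}^k(Z_l\cup\overline{Z_l}),\qquad e=\prod_{a\in\Omega}(t-a)\in\R[t].
\]
For $a\in Z_l$, let $\partial_a=\delta_l$ and $\partial_{\overline a}=\sigma\delta_l\sigma$. For $a\in\Omega$, let $\mathcal O_a$ be the ring obtained from $\C[t]$ by inverting the $t-b$, $b\in\Omega\setminus\{a\}$. We define subalgebras of $A[e^{-1}]$ by
\[
A_a=A\otimes_{\C[t]}\mathcal O_a,\qquad B_a=\exp\Bigl(\frac{\partial_a}{t-a}\Bigr)(A_a),\qquad B=\bigcap_{a\in\Omega}B_a.
\]
The open sets $\Spec(\mathcal O_a)$ cover the affine line, so $\bigcap_aA_a=A$. Since $\sigma(B_a)=B_{\overline a}$, the algebra $B$ is stable under $\sigma$.

Let $a\in Z_l$ and $\eps=t-a$. By \eqref{eq:exp}, the $\mathcal O_a$-algebra $B_a$ is generated by $u$, the $y_j$ with $j\neq l$, and
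\begin{equation}\label{eq:new}
y'=y_l+\eps^{-1}u^2,\qquad v'=v-2\eps^{-1}uy_l-\eps^{-2}u^3.
\end{equation}
In particular, it contains
\begin{equation}\label{eq:old}
\eps y_l=\eps y'-u^2\qquad\text{and}\qquad\eps^2v=\eps^2v'+2\eps uy'-u^3.
\end{equation}

\begin{lem}\label{lem:trivial}
For $a\in\Omega$, put
\[
\lambda_a=\frac1{t-a}\prod_{b\in\Omega\setminus\{a\}}\Bigl(\frac{t-b}{a-b}\Bigr)^{10},\qquad E_a=\exp(\lambda_a\partial_a).
\]
Let $G$ be the $\C[t]$-automorphism of $A[e^{-1}]$ obtained by composing the $E_a$, $a\in\Omega$, in any order. Then $G(A)=B$.
\end{lem}

\begin{proof}
It suffices to show that $G(A_a)=B_a$ for every $a$. This follows from the identities
\[
E_a(A_a)=B_a,\qquad E_b(A_a)=A_a,\qquad E_b(B_a)=B_a\qquad(b\neq a).
\]
The first holds because $\lambda_a-(t-a)^{-1}$ is a polynomial, and the second because $\lambda_b\in\mathcal O_a$.

For the third we may assume, after applying $\sigma$ if necessary, that $a\in Z_l$ for some $l$. Let $g$ be one of the above generators of $B_a$. By \eqref{eq:new}, $\eps^2g$ is a polynomial of degree at most $3$ in $u,v,y_1,\dots,y_k$ with coefficients in $\C[t]$. So $\eps^2\partial_bg$ is such a polynomial of degree at most $4$. By \eqref{eq:old}, the product of each of these variables by $\eps^2$ lies in $B_a$. Hence $\eps^{10}\partial_bg\in B_a$. As $\lambda_b\in\eps^{10}\mathcal O_a$, the locally nilpotent derivation $\lambda_b\partial_b$ maps $B_a$ into itself, and therefore $E_b(B_a)=B_a$.
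\end{proof}

\begin{notation}
We let $X_Z=\Spec(B^\sigma)$.
\end{notation}

\begin{cor}\label{cor:form}
The variety $X_Z$ is a real form of $W$. The open subsets $\{e\neq0\}$ of $X_Z$ and $W$ coincide, and $X_Z(\R)=W(\R)$. The form $\omega$ extends to a nowhere vanishing regular form on $X_Z$, and every nowhere vanishing regular form of top degree on $X_Z$ is a constant multiple of it.
\end{cor}

\begin{proof}
By Lemma \ref{lem:trivial}, $B\simeq A$ and $B[e^{-1}]=G(A[e^{-1}])=A[e^{-1}]$. The polynomial $e$ has no real root, so $\{e\neq0\}$ contains the real points of both varieties. The last assertion holds because $G$ preserves $\omega$ and the units of $B$ are constant.
\end{proof}

\subsection{Regular functions on the twisted family}

We filter $A_K$ by the degree in $u,v,y_1,\dots,y_k$, which we call the \emph{fiber degree}. The associated graded ring is the domain
\[
\mathrm{gr}\,A_K=K[u,v,y_1,\dots,y_k]/(uv+y_1^2+\cdots+y_k^2).
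\]
The reduced monomials form a $K$-basis of both rings. If $f\neq0$ has fiber degree $m$, its leading form $\hat f\in\mathrm{gr}\,A_K$ is the sum of the terms of degree $m$ in the expansion of $f$ in this basis. By a \emph{term} of $\hat f$ we mean one of these nonzero summands. The next lemma is the key computation.

\begin{lem}\label{lem:local}
Let $a\in Z_l$ and $\eps=t-a$. Then the following hold:

a) If $f\in B_a$ and $c\,u^\alpha v^\beta y^\kappa$ is a term of $\hat f$, then $3\ord_a(c)\geq-2\alpha+6\beta+2\kappa_l$.

b) The elements of $B_a$ of fiber degree at most $1$ form the free $\mathcal O_a$-module with basis $1$, $u$, $\eps^2v$, $\eps y_l$ and the $y_j$, $j\neq l$.
\end{lem}

\begin{proof}
Put $h=uy'+\eps v'=\eps v-uy_l$. For any monomial, reduced or not, and any $c\in K^*$, define the \emph{weight} of $c\,u^\alpha v^\beta y^\kappa$ to be $3\ord_a(c)+2\alpha-6\beta-2\kappa_l$. Formulas \eqref{eq:new} and \eqref{eq:old} give the following table, in which $j\neq l$:
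\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|ccccccc}
\text{element of }B_a & u & y' & \eps y_l & h & \eps^2v & v' & y_j\\ \hline
\text{class modulo }\eps B_a & u & y' & -u^2 & uy' & -u^3 & v' & y_j\\
\text{leading form} & u & \eps^{-1}u^2 & \eps y_l & -uy_l & \eps^2v & -\eps^{-2}u^3 & y_j\\
\text{weight of the leading form} & 2&1&1&0&0&0&0
\end{array}
\]
Let $\mathcal B\subset B_a$ be the family of all products
\[
g\cdot(\eps^2v)^n(v')^{n'}\prod_{j\neq l}y_j^{\kappa_j},\qquad g\in\{1,\,u,\,y',\,\eps y_l,\,h,\,uh\},\quad n,n',\kappa_j\geq0.
\]

Up to factors in $K^*$, the leading forms of the six elements $g$ are $1,u,u^2,y_l,uy_l,u^2y_l$, and those of $\eps^2v$ and $v'$ are $v$ and $u^3$. So, up to such factors, the leading forms of the members of $\mathcal B$ run exactly once through the monomials in $u,v,y_1,\dots,y_k$ of degree at most $1$ in $y_l$. These form a $K$-basis of $\mathrm{gr}\,A_K$, because its defining equation is monic of degree $2$ in $y_l$. It follows that $\mathcal B$ is a $K$-basis of $A_K$. Moreover, if $f=\sum_{b\in\mathcal B}c_bb$ has fiber degree $m$, then only members of fiber degree at most $m$ occur, and $\hat f$ is the sum of the $c_b\hat b$ over those of fiber degree $m$.

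On the other hand, since $B_a$ is the image of $A_a$ by an $\mathcal O_a$-isomorphism,
\[
B_a/\eps B_a=\C[u,v',y',(y_j)_{j\neq l}]\Big/\Bigl(uv'+y'^2+\sum_{j\neq l}y_j^2-q(a)\Bigr).
\]
Up to sign, the classes of the six elements $g$ are $1,u,y',u^2,uy',u^2y'$, and those of $\eps^2v$ and $v'$ are $u^3$ and $v'$. So, up to sign, the classes of the members of $\mathcal B$ run exactly once through the monomials of degree at most $1$ in $y'$. In particular they are linearly independent over $\C$. Consequently, for $f\in B_a$, no coefficient $c_b$ has a pole at $a$. Otherwise, multiplying $f$ by the least common denominator of the $c_b$ and reducing modulo $\eps B_a$ would give a nontrivial linear relation.

Assertion b) follows: the listed elements are the members of $\mathcal B$ of fiber degree at most $1$, and the corresponding coefficients of an element of $B_a\subset A[e^{-1}]$ of fiber degree at most $1$ have no poles outside $\Omega$.

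By the last row of the table, it also follows that $\hat f$ is a sum of multiples of monomials, each of nonnegative weight. We pass to reduced monomials by repeatedly replacing $uv$ with $-\sum_jy_j^2$. This never lowers the weight, since $uv$ and $y_l^2$ have weight $-4$ and the other $y_j^2$ have weight $0$. Collecting terms does not lower it either, which proves a).
\end{proof}

The negative contribution of $u$ at $a$ is outweighed by its contribution at $\overline a$. To state the outcome, we put
\[
\eta=\prod_{l=1}^k\prod_{a\in Z_l}(t-a),\qquad p_l=\prod_{a\in Z_l}(t-a)(t-\overline a),\qquad N=\min_l|Z_l|,
\]
so that $e=\eta\overline\eta=p_1\cdots p_k$. For $c\in K^*$, we let $\deg_t(c)$ be the degree of its numerator minus that of its denominator.

\begin{prop}\label{prop:functions}
The following hold:

a) If $f\in B$ has fiber degree $m$, then the coefficient $c$ of every term of $\hat f$ satisfies $\deg_t(c)\geq4Nm/3$.

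b) The elements of $B$ of fiber degree at most $1$ form the free $\C[t]$-module with basis $1$, $\overline\eta^2u$, $\eta^2v$, $p_1y_1,\dots,p_ky_k$.
\end{prop}

\begin{proof}
Let $c\,u^\alpha v^\beta y^\kappa$ be a term of $\hat f$ and let $a\in Z_l$. Lemma \ref{lem:local} a), applied to $f$ and to $\sigma(f)$, gives
\[
3\ord_a(c)\geq-2\alpha+6\beta+2\kappa_l,\qquad3\ord_{\overline a}(c)\geq6\alpha-2\beta+2\kappa_l.
\]
Since $c\in\C[t,e^{-1}]$, we obtain
\[
\deg_t(c)\geq\sum_{a\in\Omega}\ord_a(c)\geq\frac43\sum_{l=1}^k|Z_l|(\alpha+\beta+\kappa_l)\geq\frac43Nm.
\]
Assertion b) follows by intersecting the modules of Lemma \ref{lem:local} b) and their conjugates.
\end{proof}

\section{Real forms of $\A_\R^n$ and of $\Sph^2\times\A_\R^r$}

\begin{notation}
Let $\gamma=1+\frac k2\deg q$, so that $\gamma\geq1$. A configuration $Z$ is called \emph{admissible} if $|Z_1|>3\gamma/2$ and $|Z_l|>|Z_1|$ for all $l\geq2$. In this case $N=|Z_1|$.
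\end{notation}

\subsection{Isomorphisms between twisted families}

Theorem \ref{thm:main} will be derived from the following proposition.

\begin{prop}\label{prop:iso}
Let $Z$ and $Z'$ be admissible configurations. Then the following hold:

a) If $\Psi:X_Z\to X_{Z'}$ is an isomorphism of real varieties, then $\Psi^*t=\varphi(t)$ for a real polynomial $\varphi$ of degree one, and $\varphi(Z_1\cup\overline{Z_1})=Z'_1\cup\overline{Z'_1}$.

b) The variety $X_Z$ is rigid, and every regular function on $X_Z$ which is bounded on $X_Z(\R)$ is constant.
\end{prop}

We prepare the proof with two lemmas on the behavior of functions on the real locus. In both, $Z$ is admissible. For $f\in\R[X_Z]$ and $\tau\in\R$ with $q(\tau)>0$, we consider the polynomial function $f_\tau(\xi)=f(\tau,\sqrt{q(\tau)}\,\xi)$ on $S^{k+1}$, and we put
\[
\osc_f(\tau)=\max f_\tau-\min f_\tau.
\]

\begin{lem}\label{lem:osc}
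For $f\in\R[X_Z]$, the following hold:

a) If $f$ has fiber degree $m\geq1$, then there is a constant $C>0$ such that $\osc_f(\tau)\geq C|\tau|^{4Nm/3}\sqrt{q(\tau)}$ whenever $|\tau|$ is large and $q(\tau)>0$.

b) If $\osc_f(\tau)=O(\tau^{2N}\sqrt{q(\tau)})$ as $\tau\to+\infty$, then $\osc_f$ is a constant multiple of $p_1\sqrt q$.
\end{lem}

\begin{proof}
a) The oscillation is a norm on the finite dimensional space of real polynomial functions of degree at most $m$ on $S^{k+1}$, taken modulo constants. The reduced monomials are linearly independent on $S^{k+1}$, which is Zariski dense in $\Sph^{k+1}_\C$. So the coefficient of a given reduced monomial $\mu$ of degree $m$ is a well-defined linear map on this space, and its absolute value is at most a constant times the oscillation. If $c\mu$ is a term of $\hat f$, then the coefficient of $\mu$ in $f_\tau$ is $c(\tau)q(\tau)^{m/2}$. We conclude by Proposition \ref{prop:functions} a), noting that $q(\tau)\geq1$ for the values of $\tau$ under consideration.

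b) Since $8N/3>2N$, assertion a) shows that $f$ has fiber degree at most $1$. By Proposition \ref{prop:functions} b),
\[
f=c_0+c\,\overline\eta^2u+\overline c\,\eta^2v+\sum_{l=1}^kc_lp_ly_l,\qquad c\in\C[t],\quad c_0,\dots,c_k\in\R[t].
\]
Therefore, for real values of $t$ at which $q$ is positive,
\begin{equation}\label{eq:osc}
\osc_f^2=4q\Bigl(4|c|^2e^2+\sum_{l=1}^kc_l^2p_l^2\Bigr).
\end{equation}
The polynomial $p_1$ has degree $2N$. If $k=1$, then $e=p_1$ and the hypothesis forces $c$ and $c_1$ to be constant. If $k\geq2$, then $e,p_2,\dots,p_k$ have degree larger than $2N$, so $c=c_2=\cdots=c_k=0$ and $c_1$ is constant.
\end{proof}

For $f\in\R[X_Z]$, let $\vol_f(T)$ be the measure of the subset $\{|f|\leq T\}$ of $X_Z(\R)$ with respect to $|\omega|$.

\begin{lem}\label{lem:volume}
As $T\to+\infty$, the following hold:

a) If $f\in\R[t]$ has degree $d\geq1$, then $\vol_f(T)/T^{\gamma/d}$ has a finite positive limit.

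b) If $f\in\R[X_Z]\setminus\R[t]$, then $\vol_f(T)=O(T^{1/2})$.
\end{lem}

\begin{proof}
Assertion a) follows from \eqref{eq:measure}, since $q(\tau)^{k/2}\sim|\tau|^{\gamma-1}$ at each infinite end of $\{q>0\}$.

For b), Proposition \ref{prop:functions} b) shows that $f$ has fiber degree $m\geq1$. By Lemma \ref{lem:osc} a), there are $\tau_0,C>0$ such that $\|f_\tau\|\geq C|\tau|^{4Nm/3}$ whenever $|\tau|\geq\tau_0$ and $q(\tau)>0$. For these $\tau$, Lemma \ref{lem:remez} shows that the subset $\{|f_\tau|\leq T\}$ of $S^{k+1}$ has measure at most $C_1T^{1/(2m)}|\tau|^{-2N/3}$, where $C_1$ is independent of $\tau$ and $T$. The part of $X_Z(\R)$ where $|t|\leq\tau_0$ is compact. So \eqref{eq:measure} gives
\[
\vol_f(T)\leq C_2+C_3\,T^{1/(2m)}\int_{\tau_0}^{\infty}\tau^{\gamma-1-2N/3}\,d\tau
\]
with constants independent of $T$. The integral converges because $N>3\gamma/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:iso}]
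a) By Corollary \ref{cor:form}, $\Psi^*\omega$ is a nonzero constant multiple of $\omega$. So $\vol_{\Psi^*t}(T)$ is a positive constant times the volume $\vol_t(T)$ computed on $X_{Z'}$, and it grows like $T^\gamma$. Since $\gamma\geq1$, Lemma \ref{lem:volume} implies that $\Psi^*t=\varphi(t)$ with $\varphi\in\R[t]$ of degree one.

Replacing $\Psi$ by its inverse if necessary, we may assume that $|Z_1'|\leq|Z_1|=N$. Let $\tilde p_1=\prod_{a\in Z_1'}(t-a)(t-\overline a)$. The function $\tilde p_1y_1$ is regular on $X_{Z'}$, and we put $f=\Psi^*(\tilde p_1y_1)$. As $\Psi$ maps the real points over $\tau$ bijectively onto those over $\varphi(\tau)$, we have
\[
\osc_f(\tau)=2\,\tilde p_1(\varphi(\tau))\sqrt{q(\varphi(\tau))}
\]
whenever $q(\tau)>0$. Lemma \ref{lem:osc} b) thus applies to $f$, and yields an identity of polynomials
\[
(\tilde p_1\circ\varphi)^2\,(q\circ\varphi)=C\,p_1^2\,q,\qquad C>0.
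\]
Both $q$ and $q\circ\varphi$ have only simple roots. Comparing the multiple roots of the two sides, we find that $\tilde p_1\circ\varphi$ and $p_1$ have the same roots, as desired.

b) By Lemma \ref{lem:volume}, $X_Z(\R)$ has infinite measure, whereas the sublevel sets $\{|f|\leq T\}$ of a nonconstant regular function have finite measure. So such a function is unbounded.

Let $D$ be a locally nilpotent derivation of $\R[X_Z]$. Only finitely many affine maps of the line preserve $Z_1\cup\overline{Z_1}$. By a), the polynomial map $s\mapsto\exp(sD)(t)$, $s\in\R$, thus takes finitely many values, so $Dt=0$. The orbit of a real point $x$ under the automorphisms $\exp(sD)$ is therefore contained in the real locus of a fiber of $t$, which is compact. For every $f\in\R[X_Z]$, the polynomial $s\mapsto(\exp(sD)f)(x)$ is then bounded, so $(Df)(x)=0$. By density of the real points, $D=0$.
\end{proof}

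\subsection{Proof of Theorem \ref{thm:main}}

We now let the configuration vary.

\begin{prop}\label{prop:moduli}
For all $k$ and $q$ as in Section 2, the varieties $W$, $W\times\A_\R^1$ and $W\times\Sph^d$, $d\geq1$, have unbounded moduli of real forms.
\end{prop}

\begin{proof}
Since a family can be restricted to a coordinate subspace of its base, it suffices to treat the integers $M$ for which $N=M+2$ exceeds $3\gamma/2$. For $s=(s_1,\dots,s_M)\in\R^M$, put
\[
Z_1(s)=\{i,\ 1+2i,\ s_1+3i,\ \dots,\ s_M+Ni\}.
\]
We complete it to an admissible configuration $Z(s)$ by fixed pairwise disjoint sets $Z_2,\dots,Z_k$, each consisting of $N+1$ purely imaginary numbers with imaginary parts larger than $N$.

Suppose that $X_{Z(s)}\simeq X_{Z(s')}$, and let $\varphi(t)=\varphi_1t+\varphi_0$ be given by Proposition \ref{prop:iso} a). Comparing imaginary parts gives $\varphi_1=\pm1$. Then $\varphi(i)=\pm i$ gives $\varphi_0=0$, and $\varphi(1+2i)=1\pm2i$ gives $\varphi_1=1$. Hence $s=s'$.

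To put these varieties into a family, regard the $s_j$ as indeterminates fixed by $\sigma$, and the elements of $\Omega$ as elements of $\C[s]$. Let $\Lambda$ be obtained from $\R[s]$ by inverting the polynomials $(a-b)(\overline a-\overline b)$ for all $a\neq b$ in $\Omega$. These have no real zeros, because the imaginary parts of the elements of $\Omega$ are distinct constants. So $\Delta=\Spec(\Lambda)$ has real locus $\R^M$. The definitions of \S\ref{subsec:reglue} and the proof of Lemma \ref{lem:trivial} only use that the differences $a-b$ are invertible, so they apply with $\Lambda_\C[t]$ in place of $\C[t]$. Thus $G^{-1}\sigma G$ is a $\Lambda$-linear real structure on $A\otimes_\R\Lambda$. Its invariants define a morphism $\mathcal X\to\Delta$ with $\mathcal X_\C\simeq\Delta_\C\times W_\C$. The formula for $G$ commutes with specialization at a real point $s$, so the fiber of $\mathcal X$ over $s$ is isomorphic to $X_{Z(s)}$.

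This proves the assertion for $W$. By Proposition \ref{prop:iso} b) and Lemma \ref{lem:cancel}, the families $\mathcal X\times\A_\R^1\to\Delta$ and $\mathcal X\times\Sph^d\to\Delta$ also have pairwise non-isomorphic fibers over real points.
\end{proof}

Theorem \ref{thm:main} follows. Indeed, for $q=t$ and $k\geq1$, the varieties $W$ and $W\times\Sph^2$ give all $\A_\R^n$ with $n\geq3$ and all $\Sph^2\times\A_\R^r$ with $r\geq3$. For $q=1$ and $k=1$, the varieties $W$ and $W\times\A_\R^1$ are $\Sph^2\times\A_\R^1$ and $\Sph^2\times\A_\R^2$. \qed

\begin{rem}
The forms of $\A_\R^n$ obtained in this way are rigid for every $n\geq3$. In particular, none of them is a cylinder over a form of $\A_\R^{n-1}$. We do not know whether the $X_{Z(s)}$ remain pairwise non-isomorphic after multiplication by $\A_\R^2$.
\end{rem}

\section{Examples and applications}

\subsection{Explicit real structures on $\A_\C^3$}

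In this subsection $k=1$, we write $y=y_1$, and we identify $Z$ with $Z_1$.

\begin{example}
For $q=t$ we have $A=\C[u,v,y]$ and $t=uv+y^2$, and $Z$ is admissible as soon as it has three elements. With $\lambda_a\in\C(t)$ as in Lemma \ref{lem:trivial}, the automorphism $G$ is the composition, over $a\in Z$, of the substitutions
\begin{align*}
E_a&:(u,v,y)\mapsto(u,\ v-2\lambda_auy-\lambda_a^2u^3,\ y+\lambda_au^2),\\
E_{\overline a}&:(u,v,y)\mapsto(u-2\lambda_{\overline a}vy-\lambda_{\overline a}^2v^3,\ v,\ y+\lambda_{\overline a}v^2).
\end{align*}
By that lemma, all denominators cancel in $\Sigma_Z=G^{-1}\sigma G$, which is therefore a polynomial real structure on $\C[u,v,y]$. By Proposition \ref{prop:iso}, the real structures attached to the sets $Z=\{i,2i,si\}$, $s>2$, are pairwise non-equivalent. For rational $s$, the involution $\Sigma_Z$ preserves $\Q(i)[u,v,y]$. So $\A_\Q^3$ has infinitely many forms which are split by $\Q(i)$ and remain pairwise non-isomorphic over $\R$.
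\end{example}

Koras and Russell \cite{KR} proved that in characteristic zero, a form of $\A^3$ with an effective action of a reductive group of positive dimension is trivial. Our forms can have a finite automorphism group. The next proposition applies for instance to the real form of $\A_\R^3$ given by $q=t$ and $Z=\{i,1+2i,3i\}$.

\begin{prop}
Let $k=1$ and let $Z$ be admissible. Assume that no real affine map other than the identity preserves $Z\cup\overline Z$. Then the automorphism group of the real variety $X_Z$ is cyclic of order four.
\end{prop}

\begin{proof}
The $\C[t]$-automorphism $(u,y,v)\mapsto(iu,-y,-iv)$ of $A$ commutes with $\sigma$ and $\delta_1$. So it induces an automorphism of $X_Z$ of order four.

Conversely, let $\Psi$ be an automorphism of $X_Z$. By Proposition \ref{prop:iso} a), $\Psi^*t=t$. Put $U=\overline\eta^2u$, $Y=ey$ and $V=\eta^2v$, and let $L$ be the space of $\sigma$-invariant elements of $\C U\oplus\C Y\oplus\C V$. By the proof of Lemma \ref{lem:osc} b), $L$ consists exactly of the $f\in\R[X_Z]$ such that $\osc_f(\tau)=O(\tau^{2N}\sqrt{q(\tau)})$ and $\max f_\tau=-\min f_\tau$ whenever $q(\tau)>0$. So $\Psi^*$ preserves $L$. It also preserves the norm $f\mapsto\osc_f/(e\sqrt q)$ on $L$, see \eqref{eq:osc}.

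Fix $a\in Z$. By \eqref{eq:old}, the classes of $U,Y,V$ in $B/(t-a)B=B_a/(t-a)B_a$ are nonzero multiples of $u,u^2,u^3$, and $u$ is transcendental over $\C$ in this ring. The automorphism induced by $\Psi^*$ preserves the span of $u,u^2,u^3$, so it maps $u$ to $cu$ for some $c\in\C^*$. Hence $\Psi^*(U,Y,V)=(cU,c^2Y,c^3V)$. Since $Y\in L$ and the norm is preserved, $c^2=\pm1$. As $t,U,Y,V$ generate the fraction field of $B$, there are at most four possibilities for $\Psi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quadrics}}

Both conclusions depend only on $Q_\C$. Completing squares shows that $Q_\C$ is isomorphic either to $\A_\C^n$ or to $\Sph_\C^d\times\A_\C^r$ with $d\geq1$ and $d+r=n$. Proposition \ref{prop:moduli} gives unbounded moduli of real forms in the following cases:
\begin{itemize}
\item $\A^n$ with $n\geq3$, and $\Sph^d\times\A^r$ with $d\geq1$ and $r\geq3$, by taking $q=t$;
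\item $\Sph^d\times\A^r$ with $d\geq2$ and $r\in\{1,2\}$, by taking $q=1$ and $k=d-1$;
\item $\Sph^d$ with $d\geq3$, by taking $q=t^2+1$ and $k=d-2$.
\end{itemize}
There remain $\A^1$, $\A^2$, $\Sph^1$, $\Sph^1\times\A^1$, $\Sph^2$ and $\Sph^1\times\A^2$. By \cite{Kam} and \cite{BBP}, the first five have respectively one, one, three, four and four real forms.

Finally, let $X$ be a real form of $\Sph^1\times\A_\R^2$, so that $X_\C\simeq\Spec(\C[z^{\pm1},w_1,w_2])$. The subalgebra $\C[z^{\pm1}]$ is generated by the units, hence is stable under the real structure. It descends to a flat morphism $\pi:X\to\Gamma$, where $\Gamma$ is one of the three real forms of $\Sph^1$. All fibers of $\pi$, including the generic one, are forms of the affine plane over fields of characteristic zero, so they are affine planes by \cite{Kam}. By Sathaye \cite{Sa}, a finitely generated flat algebra over a discrete valuation ring containing $\Q$ whose two fibers are affine planes is a polynomial ring. By Bass, Connell and Wright \cite{BCW}, a finitely presented locally polynomial algebra is the symmetric algebra of a projective module. So $X$ is the total space of a vector bundle of rank $2$ on the smooth affine curve $\Gamma$, and such a bundle is determined by its determinant. The curve $\Gamma$ is a proper open subset of a smooth projective conic, whose Picard group is $\mathbb Z$, so $\mathrm{Pic}(\Gamma)$ is finite. There are thus finitely many possibilities for $X$. \qed

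\end{document}
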